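\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}\newcommand{\ii}{\mathrm i}
\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}\newcommand{\fH}{\mathfrak H}\newcommand{\fS}{\mathfrak S}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\dg}{^{\mathrm d}}
\newcommand{\DC}{\mathrm{DC}_\gamma}\newcommand{\Pac}{P_{\mathrm{ac}}}
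\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\im}{Im}

\title{On Schr\"odinger equations with two-frequency forcing of arbitrary size:
reducibility and bounded Sobolev norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\ii\partial_t\psi=(H+V(\omega t))\psi$ with $\omega\in\R^2$. Let $H$ be the Laplacian of a Zoll manifold of any dimension, or an anharmonic oscillator on the line. We prove that for every smooth bounded potential $V$, whatever its size, the equation is reducible for Lebesgue almost every $\omega$. In particular the Floquet spectrum is pure point and all Sobolev norms stay bounded for all times. The potential need not be analytic or generic, and the frequencies need not be large. The proof uses no KAM iteration. We exclude absolutely continuous spectrum by letting one frequency be complex, and then turn this qualitative information into decay of the Green function.
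\end{abstract}

\section{Introduction and statement of the main results}
\subsection{Introduction}

This paper concerns the long time behaviour of
\begin{equation}\label{eq}
\ii\partial_t\psi=\big(H+V(\omega t)\big)\psi ,
\end{equation}
where $H$ is a positive self-adjoint operator with discrete spectrum and $V$ is a smooth function on a torus, with bounded self-adjoint values. The question is whether the forcing can send energy to ever higher modes, so that the norms of $\cH^s=D(H^{s/2})$ are unbounded in time. When the spectral gaps of $H$ increase, two kinds of answers are known.

The first kind allows perturbations of any size. Building on the adiabatic method of Howland, Joye and Nenciu, Maspero and Robert \cite{MR} proved that Sobolev norms grow at most like $t^\varepsilon$, and at most like a power of $\log t$ if the time dependence is analytic. Earlier bounds of this type are due to Bourgain \cite{Bo1,Bo2} and Delort \cite{De}, and the class of perturbations was enlarged in \cite{BGMR}. These estimates do not exclude unbounded growth, and \cite{Bo1} contains a periodic example in which it occurs.

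The second kind gives uniform bounds. For most $\omega$, KAM theory conjugates \eqref{eq} to an autonomous equation, provided $V$ is small \cite{Co,DSt,BG,EK,Ba,FGN} or the driving is fast \cite{FM}. The introduction of \cite{MR} points to this theory as the known route to boundedness.

This leaves open the case of a forcing of order one with frequencies of order one. Is growth then exceptional? We show that it is, if there are two frequencies.

\begin{theorem}\label{thm:zoll}
Let $\cM$ be a Zoll manifold, for instance the circle or a round sphere, and let $V\in C^\infty(\T^2\times\cM,\R)$. For almost every $\omega\in\R^2$ the equation
\[
\ii\partial_t\psi=-\Delta\psi+V(\omega t,x)\psi
\]
is reducible and has pure point Floquet spectrum. For every $s$ there is $C_s$ such that all solutions satisfy
\[
C_s^{-1}\|\psi(0)\|_{H^s}\le\|\psi(t)\|_{H^s}\le C_s\|\psi(0)\|_{H^s},\qquad\forall t\in\R .
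\]
\end{theorem}

The same holds for anharmonic oscillators (Theorem \ref{thm:osc}). Periodic forcing is included as a special case, but the difficulty comes from the second frequency. With one frequency, Floquet's theorem diagonalizes every finite block of modes. With two this fails already for $2\times2$ matrices, because of resonances and also for topological reasons \cite{BJL}. For cocycles in compact groups, reducibility for almost every parameter is known near constants \cite{Kr1}. Far from constants the results we know are density and classification theorems \cite{Kr2,Ka,HPZ}. Here we have to treat a block far from constants, together with its coupling to infinitely many other modes.

\subsection{Main result}

Let $\cB^m$ be the Fr\'echet space of operators which are bounded from $\cH^s$ to $\cH^{s-m}$ for every $s\in\R$. Elements of $\cB^{-\infty}=\bigcap_m\cB^m$ are called smoothing, and $\cH^\infty=\bigcap_s\cH^s$. If $\Pi_1,\Pi_2,\dots$ are the eigenprojections of $H$, we put $A\dg=\sum_j\Pi_jA\Pi_j$.

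We assume that we are given $\delta>0$ and Fr\'echet spaces $\cA_0\supset\cA_1\supset\cdots$ with the following properties. All the inclusions and operations which appear are required to be continuous.
\begin{itemize}
\item[(H0)] $H\ge1$, and $\tr H^{-p}<\infty$ for some integer $p\ge1$.
\item[(H1)] $\cA_n\subset\cB^{-n\delta}$, $\cA_n$ is stable under adjoints, and $\cA_n\cA_{n'}\subset\cA_{n+n'}$.
\item[(H2)] If $A\in\cA_n$ and $B\in\cA_{n'}$, then $A\dg\in\cA_n$ and $[A\dg,B\dg]\in\cA_{n+n'+1}$.
\item[(H3)] There is a linear map $\cI:\cA_n\to\cA_{n+1}$ such that $(\cI A)^*=-\cI(A^*)$ and
$[H,\cI A]-A+A\dg\in\cA_{n+1}$ for all $A\in\cA_n$.
\end{itemize}
In the applications (H3) expresses the growth of the spectral gaps. We write $\cU(t,t')$ for the propagator of \eqref{eq}.

\begin{theorem}\label{thm:main}
Assume {\rm(H0)--(H3)}, and let $V\in C^\infty(\T^2,\cA_0)$ have self-adjoint values. For almost every $\omega\in\R^2$ there are unitary operators $\Phi(\theta)$ and a self-adjoint operator $H_\infty$ such that:
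\begin{itemize}
\item[(i)] $\Phi,\Phi^{-1}\in C^\infty(\T^2,\cB^0)$ and
$\cU(t,t')=\Phi(\omega t)\,e^{-\ii(t-t')H_\infty}\,\Phi(\omega t')^{-1}$;
\item[(ii)] $H_\infty$ has an orthonormal basis of eigenvectors in $\cH^\infty$, and the Floquet operator $-\ii\omega\cdot\partial_\theta+H+V(\theta)$ on $L^2(\T^2,\cH^0)$ has pure point spectrum;
\item[(iii)] $\sup_{t,t'}\|\cU(t,t')\|_{\cL(\cH^s)}<\infty$ for every $s\in\R$.
\end{itemize}
\end{theorem}

\begin{remark}
The exceptional set of frequencies depends on $V$, and no arithmetic condition on $\omega$ can replace it. Given a nonresonant $\omega$, take $\cH^0=\C^2$, $H=1$ and $V=\ii[\omega\cdot\partial_\theta P,P]$, where $P(\theta)$ is a smooth rank one projection with nonzero Chern number. The flow preserves the bundle $\Ran P$. It is not reducible: for a constant diagonal Hamiltonian, each entry of an invariant projection is a single Fourier mode, so the Chern number vanishes.
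\end{remark}

\begin{remark}
We prove nothing for three or more frequencies, for unbounded perturbations, or for multiplicative potentials on flat tori of dimension at least two.
\end{remark}

\subsection{Scheme of the proof}

In the Fourier variable $k\in\Z^2$, the Floquet operator describes a particle on a lattice in the constant electric field $\omega$ (see e.g.\ \cite{LCC}). Conservation of energy keeps the particle near a line, so the problem is essentially one of localization in one dimension. A nearest neighbour model of this type is treated in \cite{CW}. We proceed in four steps.

First, a normal form in the spirit of \cite{MR,BGMR} makes the time dependent part smoothing, though not small. We construct it for complex $\omega_1$ as well, an idea which goes back to Arnold \cite{Ar}.

The second step is the main one. The operator $\omega_1(k_1-\frac12)$ has a positive imaginary part on one half of the lattice and a negative one on the other half. Hence an incoming boundary condition on one side and an outgoing one on the other extend to the \emph{same} half-plane in $\omega_1$. A wave crossing the lattice without reflection therefore forces a holomorphic determinant to vanish at the boundary. The determinant is nonzero when $\im\omega_1$ is large, so this happens only for a null set of frequencies. On the other hand, we show that an absolutely continuous state is never reflected. This is an analogue of theorems of Kotani \cite{Ko} and Remling \cite{Re}, and we prove it with the asymptotic projections of Davies and Simon \cite{DS}.

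Third, absence of absolutely continuous spectrum makes the transmission through a long slab small in measure; compare \cite{BJLP}. Multiplying such factors, with fractional moments as in \cite{AM}, gives an exponentially opaque slab for a small interval of energies. By translation, such slabs occur at every energy.

Finally we eliminate double resonances, in the manner of Bourgain and Goldstein \cite{BoG}. This is elementary here, because the field gives transversality in $\omega$.

\medskip\noindent
\emph{Organization of the paper.} The four steps occupy Sections \ref{s:nf}--\ref{s:end}. Section \ref{s:app} contains the applications. The classical results we use are stated in Appendix \ref{s:A}.

\section{Reduction to a smoothing perturbation}\label{s:nf}

For $0<\gamma<1$ let
\[
\DC=\{\omega\in\R^2:\ |\omega|\le\gamma^{-1},\ |\omega\cdot k|\ge\gamma|k|^{-2}\ \ \forall k\in\Z^2\setminus\{0\}\}.
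\]
The union of these compact sets has full measure, so we fix $\gamma$ from now on. Put
\[
C_V=5\big(1+\sup_\theta\|V\|+\sup_\theta\|[H,\cI V]\|\big),
\]
where $\|\cdot\|$ is the norm of $\cL(\cH^0)$. Fix $\Lambda>\max(\gamma^{-1},4C_V)$ and let
\[
\cO=\{\omega\in\C^2:\ |\omega|\le3\Lambda,\ |\omega\cdot k|\ge\tfrac\gamma3|k|^{-2}\ \ \forall k\ne0\}.
\]
For a Fr\'echet space $X$, let $\cF(X)$ be the Fr\'echet space of Lipschitz maps $\cO\to C^\infty(\T^2,X)$ which are holomorphic in $\omega_1$ in the interior of each slice $\omega_2=\mathrm{const}$. The operator $\cD=-\ii\omega\cdot\partial_\theta$ acts on $\cF(X)$, and so does $\cD^{-1}$ on functions of mean zero. For $A\in\cF(\cB^0)$ we write $|A|=\sup_{\omega,\theta}\|A\|$, and $\Lip A$ for the Lipschitz constant in $\omega$ with respect to $\sup_\theta\|\cdot\|$.

\begin{proposition}\label{p:nf}
There are $\Psi,\Psi^{-1},Z\in\cF(\cB^0)$ and $R\in\cF(\cB^{-\infty})$ such that $Z$ is independent of $\theta$ and commutes with $H$, and
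\[
\Psi(\cD+H+V)\Psi^{-1}=\cD+H+Z+R,\qquad |Z|+|R|\le C_V,\qquad\Lip Z+\Lip R\le\tfrac18 .
\]
For real $\omega$, $\Psi$ is unitary and $Z,R$ are self-adjoint.
\end{proposition}

\begin{proof}
Let $P_N$ be the spectral projection of $H$ on $(N,\infty)$. If $A_n\in\cF(\cB^{-n\delta})$, then $A_n-P_NA_nP_N$ is smoothing and $P_NA_nP_N\to0$ in $\cF(\cB^{-(n-1)\delta})$ as $N\to\infty$. So if $N_n$ grows fast enough, $A=\sum_nP_{N_n}A_nP_{N_n}$ satisfies $A-\sum_{n<r}A_n\in\cF(\cB^{-r\delta})$ for all $r$. We then write $A\sim\sum A_n$. This procedure respects adjoints and commutators with $H$. All generators below are skew-adjoint for real $\omega$.

\emph{Step 1: off-diagonal terms.} We choose $S_n\in\cF(\cA_n)$, $n\ge1$, with $[H,S_n]\in\cF(\cA_{n-1})$. By (H1), the Lie series which they generate are finite sums modulo any $\cF(\cA_r)$. Suppose that, modulo $\cF(\cA_{n+1})$,
\[
e^{\ad(S_1+\dots+S_n)}(\cD+H+V)\equiv\cD+H+Z_0+\dots+Z_{n-1}+A_n,\qquad A_n\in\cF(\cA_n).
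\]
For $n=0$ this holds with $A_0=V$. Set $Z_n=A_n\dg$ and $S_{n+1}=\cI A_n$. Adding $S_{n+1}$ to the generator changes the left side by $-[H,S_{n+1}]$ modulo $\cF(\cA_{n+1})$. By (H3) the induction continues.

Take $S^\sharp\sim\sum S_n$ with $[H,S^\sharp]\sim\sum[H,S_n]$, and let $S=P_NS^\sharp P_N$. Then $e^S(\cD+H+V)e^{-S}=\cD+H+V_N$, where
\[
V_N=e^SVe^{-S}-\int_0^1e^{rS}\big([H,S]+(\cD S)\big)e^{-rS}\,dr .
\]
Taylor's formula gives $V_N\sim\sum Z_n$. Hence $R_1=V_N-V_N\dg$ is smoothing. As $N\to\infty$ we have $S\to0$ in $\cF(\cB^0)$, and therefore
\[
V_N-\big(V-P_N[H,\cI V]P_N\big)\to0\quad\text{in }\cF(\cB^0).
\]
The operator in parentheses does not depend on $\omega$. We fix $N$ so large that $|V_N|\le C_V/5$ and $\Lip V_N\le1/48$. Since $A\mapsto A\dg$ is a contraction,
\begin{equation}\label{nf1}
|V_N\dg|+|R_1|\le\tfrac35C_V,\qquad\Lip V_N\dg+\Lip R_1\le\tfrac1{16}.
\end{equation}

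\emph{Step 2: time dependence of the diagonal.} Now all operators commute with $H$, and by (H2) each commutator raises the index by one. Suppose that, modulo $\cF(\cA_{n+1})$,
\[
e^{\ad(T_0+\dots+T_{n-1})}\Big(\cD+\sum_rZ_r\Big)\equiv\cD+\bar Z_0+\dots+\bar Z_{n-1}+B_n,\qquad B_n\in\cF(\cA_n),
\]
starting from $B_0=V\dg$. Let $\bar Z_n$ be the mean of $B_n$ over $\T^2$, and let $T_n=\cD^{-1}(B_n-\bar Z_n)$. Adding $T_n$ changes the left side by $-(\cD T_n)$ modulo $\cF(\cA_{n+1})$, so the induction continues. With $T^\sharp\sim\sum T_n$ and $\bar Z\sim\sum\bar Z_n$, Taylor's formula gives
\[
e^{T^\sharp}(\cD+V_N\dg)e^{-T^\sharp}=\cD+\bar Z+R_2,\qquad R_2\in\cF(\cB^{-\infty}).
\]
Let $T=P_{N'}T^\sharp$ and $\Psi=e^Te^S$. Since $e^{\pm T}-1=P_{N'}(e^{\pm T^\sharp}-1)$, the required identity holds with
\[
Z=P_{N'}\bar Z,\qquad R=(1-P_{N'})V_N\dg+P_{N'}R_2+e^TR_1e^{-T}.
\]
As $N'\to\infty$, the operators $Z-P_{N'}\bar Z_0$, $P_{N'}R_2$ and $e^TR_1e^{-T}-R_1$ tend to $0$ in $\cF(\cB^0)$. Moreover $\bar Z_0$ is independent of $\omega$ and $|\bar Z_0|\le C_V/5$. Together with \eqref{nf1}, this gives the estimates for $N'$ large.
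\end{proof}

\section{Absence of absolutely continuous spectrum}\label{s:ac}

We identify $L^2(\T^2,\cH^0)$ with $\fH=\ell^2(\Z^2,\cH^0)$, and study
\[
K=K(\omega)=\omega\cdot k+H+Z+R .
\]
Let $(e_j)$ be an orthonormal basis with $He_j=\lambda_je_j$. The matrix elements of $R$ satisfy, for every $n$,
\begin{equation}\label{decay}
|R(k,j;k',j')|\le C_n(1+|k-k'|+\lambda_j+\lambda_{j'})^{-n}.
\end{equation}
The translations $(\tau_mu)(k)=u(k+m)$ obey
\begin{equation}\label{cov}
\tau_mK\tau_m^{-1}=K+\omega\cdot m .
\end{equation}
We write $\fS_1$ for the trace class and $\fS_2$ for the Hilbert--Schmidt class, with norm $\|\cdot\|_2$. We shall use the weight
\[
b=\la k_1\ra^{-1}H^{-p}.
\]
For real $\omega\in\DC$, the sum $\sum_{k_2}(1+(\omega_2k_2+y)^2)^{-1}$ is bounded uniformly in $y\in\R$. Hence
\begin{equation}\label{HS}
b\,(\omega\cdot k+H-\ii)^{-1}\in\fS_2 .
\end{equation}
This remains true if a bounded self-adjoint operator is added to $\omega\cdot k+H$.

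Let $Q$ be the projection on $\{k_1\ge1\}$ and $Q^\perp=1-Q$. Let $K_+$ and $K_-$ be the compressions of $K$ to $\Ran Q$ and $\Ran Q^\perp$. Sites on opposite sides of the cut satisfy $|k_1|,|k_1'|\le|k_1-k_1'|$. So \eqref{decay} and Schur's test give
\begin{equation}\label{cut}
K=(K_+\oplus K_-)+\Gamma,\qquad\Gamma=QRQ^\perp+Q^\perp RQ=bWb,
\end{equation}
with $W$ bounded. The operator $W$ is continuous in $\omega$ and holomorphic in $\omega_1$, and $\|\Gamma\|\le C_V$.

\subsection{Complex frequencies}

For real $\omega$ and almost every $E$, Lemma \ref{A1} allows us to define
\[
M(E)=b\,\big[(K_+-E+\ii0)^{-1}\oplus(K_--E-\ii0)^{-1}\big]\,b\in\fS_2 .
\]
Note the opposite signs on the two half-lattices.

\begin{proposition}\label{p:det}
For almost every $\omega\in\DC$, the operators $1+M(E)W$ and $1+M(E)^*W$ are invertible for almost every $E\in\R$.
\end{proposition}

\begin{proof}
Fix $\omega_2\in\R$ such that $F=\{a\in\R:(a,\omega_2)\in\DC\}$ has positive measure. Let
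\[
\Omega=\{a+\ii\varepsilon:\ \dist(a,F)<\varepsilon<\Lambda\}.
\]
Since $\Lambda>\gamma^{-1}$, this is a Jordan domain with rectifiable boundary. Each $\omega_1=a+\ii\varepsilon\in\overline\Omega$ is within $\sqrt2\,\varepsilon$ of $F$. Therefore
\[
|\omega\cdot k|\ge\max\big(\varepsilon|k_1|,\ \gamma|k|^{-2}-\sqrt2\,\varepsilon|k_1|\big)\ge\tfrac\gamma3|k|^{-2},
\]
and $(\omega_1,\omega_2)\in\cO$. The Lipschitz bound in Proposition \ref{p:nf} gives $\|\im(Z+R)\|\le\varepsilon/4$. Consequently
\begin{equation}\label{sign}
\pm\im\big(K_\pm-\tfrac12\omega_1\big)\ge\varepsilon/4 .
\end{equation}
For $\omega_1\in\Omega$ and $\pm\im z\le0$ we can thus define
\[
M_\pm(\omega_1,z)=b\,(K_\pm-\tfrac12\omega_1-z)^{-1}b,\qquad\mp\im M_\pm\ge0 .
\]

Fix $\sigma\in\R$, and let $G_0=(\omega\cdot k+H-\frac12\omega_1-\sigma)^{-1}$. This operator is diagonal. Summing first over $k_2$, we see that $bG_0\in\fS_2$ and $\im(bG_0b)\in\fS_1$. Two applications of the resolvent identity show that $(M_+\oplus M_-)(\omega_1,\sigma)-bG_0b\in\fS_1$. So $M_\pm(\cdot,\sigma)$ are holomorphic functions on $\Omega$ with values in $\fS_2$, whose imaginary parts have a sign and are of trace class.

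Consider the regularized determinant
\[
\Delta(\omega_1)=\det{}_2\big(1+(M_+\oplus M_-)(\omega_1,\sigma)\,W(\omega_1)\big),
\]
which is holomorphic on $\Omega$. Let $G=(K_+\oplus K_--\frac12\omega_1-\sigma)^{-1}$. If $4C_V<\varepsilon<\Lambda$, then $\|G\Gamma\|<1$ by \eqref{sign}. Since $G\Gamma=GbWb$ and $bGbW$ have the same nonzero spectrum, $\Delta(\omega_1)\neq0$ for such $\varepsilon$. Thus $\Delta\not\equiv0$.

We transfer these functions to the half-plane by a conformal map. By Lemma \ref{A1}(i) and Theorem \ref{A3}(i), $M_\pm(\cdot,\sigma)$ have nontangential limits in $\fS_2$ at almost every point of $\partial\Omega$. The determinant is continuous on $\fS_2$, so $\Delta$ has such limits too, and they are nonzero almost everywhere. At a density point of $F$, the vertical approach is nontangential.

The set of $(\omega,\sigma)$ for which the vertical limits exist and the limit of $\Delta$ is nonzero is a Borel set. By Fubini's theorem, for almost every $\omega\in\DC$ the following holds for almost every $\sigma$. The limit
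\[
\widetilde M(\sigma)=\lim_{\varepsilon\downarrow0}(M_+\oplus M_-)(\omega_1+\ii\varepsilon,\sigma)
\]
exists, and $1+\widetilde M(\sigma)W$ is invertible.

It remains to identify this limit. For $f\in\Ran Q^\perp$, the function $z\mapsto\la f,M_-(\omega_1+\ii\varepsilon,z)f\ra$ is a Herglotz function which is continuous up to the real axis. Finitely supported vectors form a core of $K_-(\omega)$, and the resolvents are bounded by $1/\im z$. So for $\im z>0$ this function converges, as $\varepsilon\to0$, to $\la f,b(K_-(\omega)-\frac12\omega_1-z)^{-1}bf\ra$. The same argument applies to $M_+$ in the lower half-plane. Lemma \ref{A2}(i), applied to a countable dense set of $f$, gives $\widetilde M(\sigma)=M(\sigma+\frac12\omega_1)$ almost everywhere.

Finally $W=W^*$ for real $\omega$. Hence $1+WM(E)^*$ is invertible, and so is $1+M(E)^*W$.
\end{proof}

\subsection{Absence of reflection}

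Fix $\omega\in\DC$. Write $\psi_t=e^{-\ii tK}\psi$, and let $\Pac$ be the projection on the absolutely continuous subspace of $K$. Call $\psi$ \emph{regular} if its spectral measure has a density which is bounded, say by $c$, and supported in a compact interval $I$. Regular vectors are dense in every subspace of $\Ran\Pac$ which reduces $K$. By Plancherel's theorem,
\begin{equation}\label{smooth}
\int_\R|\psi_t\ra\la\psi_t|\,dt\le2\pi c\,1_I(K),\qquad\int_\R\|b\psi_t\|^2dt\le2\pi c\,\|b1_I(K)\|_2^2<\infty .
\end{equation}

The current $J=\ii[K,Q]$ has the form $bW'b$ with $W'$ bounded. So $[(K-\ii)^{-1},Q]\in\fS_1$, and by Theorem \ref{A3}(ii) the strong limits
\[
P^\pm=\lim_{t\to\pm\infty}e^{\ii tK}Qe^{-\ii tK}\Pac
\]
exist. They are orthogonal projections which commute with $K$ and satisfy $P^\pm\le\Pac$.

They also commute with translations. Indeed, let $\Pi$ be the projection on a layer $\{k_1=x\}$, and let $K_Z=\omega\cdot k+H+Z$. Then $b^{-1}\Pi Rb^{-1}$ is bounded, so
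\[
(K_Z-\ii)^{-1}\Pi-\Pi(K-\ii)^{-1}=(K_Z-\ii)^{-1}\Pi R(K-\ii)^{-1}\in\fS_1 .
\]
As $K_Z$ has pure point spectrum, Theorem \ref{A3}(ii) shows that $\Pi e^{-\ii tK}\Pac\to0$ strongly. Now $\tau_mQ\tau_m^{-1}-Q$ is, up to sign, a finite sum of layer projections, and the claim follows from \eqref{cov}.

\begin{lemma}\label{l:refl}
$P^+P^-=0$ and $P^++P^-=\Pac$.
\end{lemma}

\begin{proof}
Let $\psi\in\Ran P^-$ be regular. For $x\in\N$ choose $m\in\Z^2$ with $m_1=x$ and $0\le\omega\cdot m<|\omega_2|$, and put $\psi^x=\tau_m\psi$. These vectors belong to $\Ran P^-$ and are regular, with $c$ and $I$ independent of $x$. Moreover $\|P^+\psi^x\|=\|P^+\psi\|$. As $x\to\infty$, $\psi^x$ tends weakly to zero and $\|Q\psi^x\|\to0$.

By \eqref{smooth}, the operators $\rho_x=\int_0^\infty|\psi^x_t\ra\la\psi^x_t|\,dt$ satisfy $0\le\rho_x\le2\pi c\,1_I(K)P^-$. Let $\rho$ be a weak limit point. For fixed $s$,
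\[
\rho_x-e^{-\ii sK}\rho_xe^{\ii sK}=\int_0^s|\psi^x_t\ra\la\psi^x_t|\,dt\to0\quad\text{weakly},
\]
so $\rho$ commutes with $K$. The operator $J_I=1_I(K)J1_I(K)$ is of trace class, and $\frac d{dt}\|Q\psi^x_t\|^2=\la\psi^x_t,J\psi^x_t\ra$. Hence, along the subsequence,
\[
\tr(\rho J_I)=\lim\tr(\rho_xJ_I)=\lim\big(\|P^+\psi^x\|^2-\|Q\psi^x\|^2\big)=\|P^+\psi\|^2 .
\]

We compute this trace in a second way. Split $\Ran(1_I(K)P^-)$ into orthogonal cyclic subspaces. Choose generators $\varphi^n$ whose spectral densities are indicator functions. Then $\sum_n\int_\R|\varphi^n_t\ra\la\varphi^n_t|\,dt=2\pi1_I(K)P^-$. With $\chi^n=\rho^{1/2}\varphi^n\in\Ran P^-$ we get
\[
2\pi\tr(\rho J_I)=\sum_n\int_\R\la\chi^n_t,J\chi^n_t\ra\,dt=\sum_n\big(\|P^+\chi^n\|^2-\|\chi^n\|^2\big)\le0 .
\]
Thus $P^+\psi=0$, and $P^+P^-=0$ by density. The same argument with $Q^\perp$ in place of $Q$, and $x\to-\infty$, gives $(\Pac-P^+)(\Pac-P^-)=0$. Expanding this product proves the second identity.
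\end{proof}

\begin{proposition}\label{p:ac}
For almost every $\omega\in\DC$, none of $K$, $K_+$, $K_-$ has absolutely continuous spectrum.
\end{proposition}

\begin{proof}
Let $\omega$ be as in Proposition \ref{p:det}, and let $\psi\in\Ran P^+$ be regular. By Lemma \ref{l:refl},
\[
\|Q\psi_{-T}\|\to0,\qquad\|Q^\perp\psi_T\|\to0\qquad(T\to+\infty).
\]
By \eqref{smooth}, the functions
\[
w_T(E)=\int_{-T}^\infty e^{\ii tE}b\psi_t\,dt=-\ii e^{-\ii TE}\,b(K-E-\ii0)^{-1}\psi_{-T}
\]
converge in $L^2(\R,\fH)$ to $w(E)=\int_\R e^{\ii tE}b\psi_t\,dt$. The resolvent identity associated with \eqref{cut} gives
\[
Qw_T+b(K_+-E-\ii0)^{-1}b\,QWw_T=-\ii e^{-\ii TE}\,b(K_+-E-\ii0)^{-1}Q\psi_{-T}.
\]
By Lemma \ref{A1}(ii), the right side tends to zero in measure on bounded intervals. Hence
\[
Qw+b(K_+-E-\ii0)^{-1}b\,QWw=0 .
\]
Using instead $\int_{-\infty}^T$, the resolvent $(K-E+\ii0)^{-1}$ and the vector $Q^\perp\psi_T$, we obtain
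\[
Q^\perp w+b(K_--E+\ii0)^{-1}b\,Q^\perp Ww=0 .
\]
Together these equations say that $(1+M(E)^*W)w(E)=0$ almost everywhere. So $w=0$, and $\psi=0$ because $b$ is injective. This proves $P^+=0$.

For regular $\psi\in\Ran P^-$ the two time directions are exchanged, and we find $(1+M(E)W)w(E)=0$. Hence $P^-=0$, and $\Pac=0$.

By \eqref{HS} and \eqref{cut}, the resolvents of $K$ and $K_+\oplus K_-$ differ by a trace class operator. The statement on $K_\pm$ follows from Theorem \ref{A3}(ii).
\end{proof}

\section{Decay of the Green function}\label{s:green}

In this section $\omega$ is fixed as in Proposition \ref{p:ac}, and constants may depend on it. We choose the basis $(e_j)$ so that $(H+Z)e_j=d_je_j$. Then $|d_j-\lambda_j|\le C_V$, and by (H0)
\begin{equation}\label{count}
\#\{j:\lambda_j\le r\}\le Cr^p .
\end{equation}
We use a large integer $\ell$, and put
\[
q=p+4,\qquad L=\ell^{4q+6}.
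\]
The notation $O(L^{-\infty})$ means a bound $C_nL^{-n}$ for every $n$.

Let $R_\ell$ keep only the entries of $R$ with $\lambda_j,\lambda_{j'}\le\ell$ and $|k-k'|\le\ell$. By \eqref{decay}, $\|R-R_\ell\|=O(L^{-\infty})$. Let $K_\ell=\omega\cdot k+H+Z+R_\ell$, acting on the modes $\lambda_j\le\ell$. It satisfies \eqref{cov}.

A \emph{slab} is a set defined by an interval of values of $k_1$, with no restriction on $k_2$. For a slab $B$, let $1_B$ be the corresponding projection. Let $G_B(z)$ be the resolvent of the compression of $K_\ell$ to $B$, extended by zero.

\subsection{Barriers}

Let $\chi_n$ be the projection on the block $\{(n-1)\ell<k_1\le n\ell\}$. The operator $K_\ell$ couples a block only to itself and its two neighbours. Let $G_n$ be the resolvent in the slab $\{0<k_1\le n\ell\}$, and set
\[
b_n=\la k_1-n\ell\ra^{-1}H^{-p},\qquad F_n(E)=b_nG_n(E)b_{n-1}.
\]

\begin{lemma}\label{l:F}
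$\displaystyle\max_{2\le n\le\ell}\int_0^1\|F_n(E)\|^{1/2}dE\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{HS} and Lemma \ref{A1}(ii), the set of $E\in[0,1]$ where $\|F_n(E)\|>t$ has measure at most $C/t$, uniformly in $\ell$ and $n$. So the functions $\|F_n\|^{1/2}$ are uniformly integrable. It suffices to show that every sequence $(\ell,n)$ with $\ell\to\infty$ has a subsequence along which $F_n\to0$ in measure.

Choose $m,m'\in\Z^2$ with $m_1=n\ell$, $m_1'=(n-1)\ell$ and $\omega\cdot m,\ \omega\cdot m'\in[0,|\omega_2|)$. We may assume that $\omega\cdot m\to c$ and $\omega\cdot m'\to c'$. We have $b_n=\tau_m^{-1}b\tau_m$ and $b_{n-1}=\tau_{m'}^{-1}b\tau_{m'}$.

Let $\Xi_r$ be the finite rank projection on $\{|k|\le r,\ \lambda_j\le r\}$. Then
\[
\|b(1-\Xi_r)(\omega\cdot k+H-\ii)^{-1}\|_2\to0\qquad(r\to\infty).
\]
By Lemma \ref{A1}(ii), replacing $b$ by $b\Xi_r$ in both factors changes $F_n$ by a quantity which is small in measure for large $r$, uniformly in $\ell$. We are thus reduced to a single matrix element $\la f,G_n(E)f'\ra$. Here $f=\tau_m^{-1}g$ and $f'=\tau_{m'}^{-1}g'$, where $g,g'$ are fixed vectors of the lattice basis. We may assume $g\in\Ran Q^\perp$, since otherwise $f$ lies outside the slab.

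Seen from $m$, the slab operator converges to $K_-+c$ on finitely supported vectors. Seen from $m'$, it converges to $K+c'$. Such vectors form a core, so for $\im z>0$
\[
\la f,G_n(z)f\ra\to\la g,(K_-+c-z)^{-1}g\ra,\qquad\la f',G_n(z)f'\ra\to\la g',(K+c'-z)^{-1}g'\ra .
\]
The mixed terms tend to zero. Indeed $\|[k_1,G_n(z)]\|\le C(\im z)^{-2}$, and the values of $k_1$ on $f$ and $f'$ differ by $\ell+O(1)$.

Hence the four Herglotz functions $\la f+\zeta f',G_n(z)(f+\zeta f')\ra$, with $\zeta^4=1$, have a common limit. By Proposition \ref{p:ac}, this limit has real boundary values almost everywhere. By Lemma \ref{A2}(ii), their boundary values converge in measure to a common limit. Polarization gives $\la f,G_n(E)f'\ra\to0$ in measure.
\end{proof}

Consider a slab $B=\{x<k_1\le x+\ell^2\}$, divided into $\ell$ blocks of width $\ell$. We call it a \emph{barrier at energy $E$} if $\|G_B(E)\|\le2\ell^q$ and the part of $G_B(E)$ connecting the first and last blocks has norm at most $e^{-\ell}$. This condition is symmetric in the two ends, since $G_B(E)$ is self-adjoint.

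\begin{proposition}\label{p:bar}
Let $\ell$ be large. For every $E\in\R$, each of the regions $\frac L4<k_1<\frac L2$ and $-\frac L2<k_1<-\frac L4$ contains a barrier at energy $E$.
\end{proposition}

\begin{proof}
For $n\ge2$, the resolvent identity gives
\[
\chi_nG_n\chi_1=-\chi_nG_n(\chi_nR_\ell\chi_{n-1})G_{n-1}\chi_1 .
\]
As in \eqref{cut}, $\chi_nR_\ell\chi_{n-1}=b_{n-1}W_nb_{n-1}$ with $\|W_n\|\le C$. Therefore
\[
\|b_n\chi_nG_n\chi_1\|\le C\|F_n\|\,\|b_{n-1}\chi_{n-1}G_{n-1}\chi_1\|,
\]
and by iteration
\begin{equation}\label{prod}
\|\chi_\ell G_\ell\chi_1\|\le C\ell^{1+p}\,\|G_1\|\prod_{n=2}^\ell\big(C\|F_n\|\big).
\end{equation}

By \eqref{count}, $\|G_n(\ii)\|_2^2\le C\ell^{2+p}$ for $n\le\ell$. So the $\ell$ slab operators together have at most $C\ell^{3+p}$ eigenvalues in $[-1,2]$. Outside a subset of $[0,1]$ of measure $O(1/\ell)$, we thus have $\|G_n(E)\|\le\ell^q$ for all $n\le\ell$. By Lemma \ref{l:F} and Markov's inequality, we can choose such an energy $E_0$ for which also
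\[
\frac1{\ell-1}\sum_{n=2}^\ell\|F_n(E_0)\|^{1/2}\le\eta_\ell,\qquad\eta_\ell\to0 .
\]
If $|E-E_0|\le\ell^{-2q-2}$, then $\|G_n(E)\|\le2\ell^q$ and $\|F_n(E)\|\le\|F_n(E_0)\|+1/\ell$. The inequality of arithmetic and geometric means gives
\[
\prod_{n=2}^\ell\|F_n(E)\|\le(\eta_\ell+\ell^{-1/2})^{2(\ell-1)}.
\]
By \eqref{prod}, the slab $\{0<k_1\le\ell^2\}$ is a barrier for all these $E$, once $\ell$ is large. By \eqref{cov}, the slab $\{m_1<k_1\le m_1+\ell^2\}$ is then a barrier at energy $E$ whenever
\begin{equation}\label{hit}
|E-\omega\cdot m-E_0|\le\ell^{-2q-2}.
\end{equation}

Let $\alpha=\omega_1/\omega_2$ and $N=\ell^{4q+5}$. By Dirichlet's theorem there is a reduced fraction $a/r$ with $r\le N$ and $|r\alpha-a|\le1/N$. Since $\omega\in\DC$, we have $r\ge c\sqrt N$. Any $r$ consecutive multiples of $\alpha$ are $2/r$-dense modulo $1$, and $1/r=o(\ell^{-2q-2})$. Hence for every $E$, condition \eqref{hit} has a solution $m$ with $m_1$ in any prescribed set of $N$ consecutive integers. As $N+\ell^2=o(L)$, the proposition follows.
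\end{proof}

\subsection{Generalized eigenfunctions}

By a \emph{solution at energy $E$} we mean a function $u(k,j)$ which satisfies $Ku=Eu$ pointwise and
\[
\|u\|_*:=\sup_{k_1,j}\ \la k_1\ra^{-1}\lambda_j^{-p}\,\|u(k_1,\cdot,j)\|_{\ell^2(\Z)}<\infty .
\]
Then $\tau_mu$ is a solution at energy $E-\omega\cdot m$, and $\|\tau_mu\|_*\le C\la m\ra\|u\|_*$. By \eqref{decay},
\begin{equation}\label{point}
|(E-\omega\cdot m-d_j)\,u(m,j)|\le C_n\la m\ra\lambda_j^{-n}\|u\|_* .
\end{equation}

Fix $C_0=C_0(\gamma)\ge1$ such that $|k_1|\le L$ and $|\omega\cdot k|\le4L$ imply $|k|\le C_0L$, for all $\omega\in\DC$. Let $\Sigma_L$ be the spectrum of the compression of $K$ to the box $\{|k|\le C_0L,\ \lambda_j\le L^2\}$.

\begin{lemma}\label{l:loc}
Let $u$ be a solution at energy $E$ with $\|u\|_*\le1$, and let $\lambda_j\le L^2$. Uniformly in $u$, $E$ and $j$:
\begin{itemize}
\item[(i)] $\min\{1,\dist(E,\Sigma_L)\}\,|u(0,j)|=O(L^{-\infty})$;
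\item[(ii)] if $|E-d_j|\ge3L$, then $u(0,j)=O(L^{-\infty})$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $\lambda_j>\ell$. By \eqref{decay}, the basis vector at $(0,j)$ is an approximate eigenvector, so $\dist(d_j,\Sigma_L)=O(L^{-\infty})$. Both claims then follow from \eqref{point}.

Now let $\lambda_j\le\ell$. Let $v$ be the restriction of $u$ to $|k_1|\le L$ and to the modes on which $K_\ell$ acts. Then $\|v\|\le L^C$. On $\{|k_1|\le L-\ell\}$, the function $(K_\ell-E)v=-(R-R_\ell)u$ has norm $O(L^{-\infty})$.

Take barriers $B_\pm$ as in Proposition \ref{p:bar}, and let $I$ be the slab between them. Put
\[
w=1_Iv-\sum_\pm G_{B_\pm}(E)\,R_\ell1_Iv .
\]
We claim that $\|(K_\ell-E)w\|=O(L^{-\infty})$. On $B_\pm$ this function vanishes. Beyond the barriers it involves only the values of $w$ on their outer blocks, which are $O(e^{-\ell}L^C)$. On $I$ it differs from $(K_\ell-E)v$ by a term involving only the values of $v-w$ on their inner blocks. If $v_{\rm out}$ is the part of $v$ beyond the barriers, then
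\[
1_{B_\pm}(v-w)=G_{B_\pm}(E)\big((K_\ell-E)v-R_\ell v_{\rm out}\big).
\]
Since $R_\ell v_{\rm out}$ meets $B_\pm$ only in the outer block, this is $O(L^{-\infty})$ on the inner block. The claim is proved.

Next we cut off in $k_2$. Let $\xi_r$ be the projection on $\{|\omega\cdot k-E|\ge r\}$. On the modes considered, $|H+Z|\le L/2$. So for $r\ge L$,
\[
\tfrac L2\|\xi_rw\|\le\|(K_\ell-E)w\|+C\|\xi_{r-|\omega|\ell}\,w\| .
\]
As $\ell=o(L)$, this can be iterated any fixed number of times, and $\|\xi_{3L/2}\,w\|=O(L^{-\infty})$.

If $|E|\ge2L$, it follows that $u(0,j)=w(0,j)=O(L^{-\infty})$. This proves (ii), and also (i) for such $E$. If $|E|<2L$, then $w'=(1-\xi_{2L})w$ is supported in the box, and $w'(0,j)=u(0,j)$. Moreover
\[
(K_\ell-E)w'=(1-\xi_{2L})(K_\ell-E)w+\xi_{2L}R_\ell\,\xi_{3L/2}\,w-R_\ell\,\xi_{2L}w=O(L^{-\infty}).
\]
Hence $\|(K-E)w'\|=O(L^{-\infty})$, which gives (i).
\end{proof}

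\section{Localization and reducibility}\label{s:end}

Let $\Sigma_L'=\{d_j:\lambda_j\le L^2\}$, $C_1=5C_0$ and $\nu=4p+10$.

\begin{lemma}\label{l:mel}
For almost every $\omega\in\DC$ and all large integers $L$,
\begin{align}
\dist(\Sigma_L+\omega\cdot m,\Sigma_L)&\ge L^{-\nu}&&\text{if }C_1L\le|m|\le L^2,\label{mel1}\\
\dist(\Sigma_L'+\omega\cdot m,\Sigma_L')&\ge L^{-\nu}&&\text{if }0<|m|\le L^2.\label{mel2}
\end{align}
\end{lemma}

\begin{proof}
By the min-max principle, the ordered eigenvalues forming $\Sigma_L$ are Lipschitz functions of $\omega\in\DC$ with constant $C_0L+\frac18$. Those forming $\Sigma_L'$ are Lipschitz with constant $\frac18$. In both cases the difference $E(\omega)-E'(\omega)$ of two of them has Lipschitz constant at most $|m|/2$.

The set where $|\omega\cdot m+E(\omega)-E'(\omega)|<L^{-\nu}$ therefore meets each line parallel to $m$ in a set of diameter at most $4L^{-\nu}$. Its measure is $O(L^{-\nu})$. There are $O(L^4)$ values of $m$, and $O(L^{4+4p})$ pairs of eigenvalues by \eqref{count}. The excluded measure is $O(L^{-2})$, and the Borel--Cantelli lemma applies.
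\end{proof}

From now on $\omega$ satisfies the conclusions of Proposition \ref{p:ac} and Lemma \ref{l:mel}. Put $C_2=2C_V+1$.

\begin{lemma}\label{l:dec}
Let $u$ be a solution with $u(0,j_0)=1$ and $\|u\|_*\le A$. If $m\ne0$ or $|\lambda_j-\lambda_{j_0}|>C_2$, then for every $n$
\[
|u(m,j)|\le C_{n,A}\,r^{-n},\qquad r=\max(|m|,\lambda_j,\lambda_{j_0}).
\]
The constant does not otherwise depend on $u$, $j_0$ or the energy.
\end{lemma}

\begin{proof}
We may assume that $r$ is large in terms of $A$. Let $\ell$ be the least integer with $r\le L^2$. Then $r\ge L^2/2$. Let $E$ be the energy of $u$. We distinguish three cases.

\emph{Case 1: $|m|\ge C_1L$.} Lemma \ref{l:loc}(i) at the site $(0,j_0)$ gives $\dist(E,\Sigma_L)=O(L^{-\infty})$. By \eqref{mel1}, $\dist(E-\omega\cdot m,\Sigma_L)\ge L^{-\nu}/2$. Now apply Lemma \ref{l:loc}(i) to $\tau_mu$.

In the other two cases $|m|<C_1L$, so that $r=\max(\lambda_j,\lambda_{j_0})$.

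\emph{Case 2: $|\lambda_j-\lambda_{j_0}|\ge r/2$.} By \eqref{point}, $|E-d_{j_0}|\le CA$. Hence
\[
|E-\omega\cdot m-d_j|\ge r/2-CL-C(1+A)\ge3L .
\]
Apply Lemma \ref{l:loc}(ii) to $\tau_mu$.

\emph{Case 3: $\lambda_j,\lambda_{j_0}\ge r/2$.} Now \eqref{point} gives $E-d_{j_0}=O(L^{-\infty})$. We also have $|d_{j_0}-\omega\cdot m-d_j|\ge L^{-\nu}$. This follows from \eqref{mel2} if $m\neq0$, and from the choice of $C_2$ if $m=0$. A second use of \eqref{point}, at $(m,j)$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{HS} and Theorem \ref{A3}(iii), there is a nonzero solution at spectrally almost every energy. After a translation and a normalization, Lemma \ref{l:dec} shows that it belongs to $\fH$. So the spectral measures are carried by the countable set of eigenvalues, and $K$ has pure point spectrum.

By \eqref{cov}, $\Z^2$ acts on the eigenvalues by $E\mapsto E-\omega\cdot m$, and this action is free. Choose one eigenspace in each orbit, and an orthonormal basis in it. We obtain eigenvectors $u_a$, with eigenvalues $E_a$, such that $(\tau_mu_a)_{m,a}$ is an orthonormal basis of $\fH$. Translating each $u_a$, we may assume that $|u_a|$ attains its maximum at a site $(0,j_a)$. Put $\mu_a=\lambda_{j_a}$.

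The function $u=u_a/u_a(0,j_a)$ is bounded by $1$. The eigenvalue equation and \eqref{decay} give $|(E_a-\omega\cdot k-d_j)u(k,j)|\le C$. Summing over $k_2$ we find $\|u\|_*\le C$, with $C$ independent of $a$. Since $|u_a(0,j_a)|\le1$, Lemma \ref{l:dec} yields, uniformly in $a$,
\begin{equation}\label{sule}
|u_a(m,j)|\le C_n(|m|+\lambda_j+\mu_a)^{-n}\qquad\text{unless }m=0\text{ and }|\lambda_j-\mu_a|\le C_2 .
\end{equation}
In particular
\[
\phi_a(\theta)=\sum_{m,j}u_a(m,j)e^{\ii m\cdot\theta}e_j\in C^\infty(\T^2,\cH^\infty).
\]

Orthonormality of the $\tau_mu_a$ means that $(\phi_a(\theta))_a$ is orthonormal for every $\theta$. If $r$ is large and $\mu_a\le r$, then by \eqref{sule} at least half of the mass of $\phi_a(0)$ lies in the modes $\lambda_j\le2r$. Bessel's inequality and \eqref{count} give $\#\{a:\mu_a\le r\}\le Cr^p$. So for each $j$ the series $\sum_a|\la e_j,\phi_a(\theta)\ra|^2$ converges uniformly. Its sum is at most $1$, and has mean $1$ because the $\tau_mu_a$ are complete. Thus it equals $1$ everywhere, and $(\phi_a(\theta))_a$ is an orthonormal basis for every $\theta$.

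Define the unitary operator $\Theta(\theta)c=\sum_ac_a\phi_a(\theta)$, and let $h^s$ be the space with norm $\|(\mu_a^{s/2}c_a)\|_{\ell^2}$. By \eqref{sule}, $\Theta=\Theta_0+\Theta_1(\theta)$. Here $\Theta_1$ and all its derivatives have rapidly decreasing entries, while $\Theta_0$ is constant and has entries only where $|\lambda_j-\mu_a|\le C_2$. The operator $\Theta_0=\Theta-\Theta_1$ is bounded from $h^0$ to $\cH^0$. A dyadic decomposition then shows that it is bounded from $h^s$ to $\cH^s$ for every $s$. The same reasoning applies to the adjoints. Hence $\Theta$ and $\Theta^{-1}$ are smooth functions of $\theta$ with values in $\cL(h^s,\cH^s)$ and $\cL(\cH^s,h^s)$.

Let $Y(\theta)=\Psi(\theta)^{-1}\Theta(\theta)$ and $\mathcal E=\mathrm{diag}(E_a)$. By Proposition \ref{p:nf}, each function $e^{-\ii tE_a}\Psi(\omega t)^{-1}\phi_a(\omega t)$ solves \eqref{eq}. Therefore
\[
\cU(t,t')=Y(\omega t)\,e^{-\ii(t-t')\mathcal E}\,Y(\omega t')^{-1}.
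\]
This proves (i) and (ii), with $\Phi(\theta)=Y(\theta)Y(0)^{-1}$ and $H_\infty=Y(0)\mathcal EY(0)^{-1}$. Statement (iii) follows because $e^{-\ii t\mathcal E}$ is an isometry of every $h^s$. Finally we let $\gamma$ tend to zero along a sequence.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Zoll manifolds}

We prove Theorem \ref{thm:zoll}. More generally, $V$ may be any smooth family of self-adjoint pseudodifferential operators of order zero.

After scaling the metric and the time, the geodesics have length $2\pi$. By a theorem of Colin de Verdi\`ere \cite{CdV}, there is a self-adjoint operator $A_0$, equal to $\sqrt{-\Delta}$ up to a pseudodifferential operator of order $-1$, whose spectrum lies in a translate of $\Z$. On the circle one simply takes $\sqrt{-\Delta}$. A finite rank modification makes $A_0\ge1$. We put $H=A_0^2$ and absorb the operator $-\Delta-H$, which has order zero, into $V$. Then $\cH^s=H^s(\cM)$, and (H0) follows from Weyl's law.

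Let $\cA_n$ be the space of pseudodifferential operators of order $-n$, and $\delta=1$. Then (H1) holds, and commutators gain one order. For $A\in\cA_n$, the family $A(t)=e^{\ii tA_0}Ae^{-\ii tA_0}$ is $2\pi$-periodic. By Egorov's theorem it is continuous with values in $\cA_n$, and depends continuously on $A$; see \cite{BGMR}. Thus
\[
A\dg=\frac1{2\pi}\int_0^{2\pi}A(t)\,dt,\qquad X=\frac\ii{2\pi}\int_0^{2\pi}(t-\pi)A(t)\,dt
\]
belong to $\cA_n$, which gives (H2). Integration by parts shows that $[A_0,X]=A'$, where $A'=A-A\dg$. Put $\cI A=\frac14(A_0^{-1}X+XA_0^{-1})$. Then
\[
[H,\cI A]=\tfrac14\big(2A'+A_0^{-1}A'A_0+A_0A'A_0^{-1}\big)\equiv A'\pmod{\cA_{n+1}} .
\]
So (H3) holds, and Theorem \ref{thm:main} applies. The lower bound in Theorem \ref{thm:zoll} is the upper bound for $\cU(0,t)$.

\medskip\noindent
\emph{Comparison with previous results.} For potentials of any size, the bounds were $t^\varepsilon$ in the smooth case \cite{Bo2,De,MR} and powers of $\log t$ in the analytic case \cite{Bo1,MR}. They hold for all, or all Diophantine, frequencies. Reducibility on Zoll manifolds was obtained in \cite{FGN} for small perturbations, with any number of frequencies.

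\subsection{Simple spectrum and anharmonic oscillators}

Suppose that the eigenvalues of $H\ge1$ are simple, and that for some $\mu>0$
\begin{equation}\label{gap}
\lambda_{j+1}-\lambda_j\ge cj^\mu,\qquad\lambda_j\le Cj^{1+\mu}.
\end{equation}
Then Theorem \ref{thm:main} applies to every self-adjoint $V\in C^\infty(\T^2,\cB^0)$.

To see this, take $\delta=2\mu/(1+\mu)$ and $\cA_n=\cB^{-n\delta}$. Conditions (H0)--(H2) are clear, since diagonal matrices commute. Set $(\cI A)_{jj'}=A_{jj'}/(\lambda_j-\lambda_{j'})$ for $j\ne j'$, with zero diagonal. Then $[H,\cI A]=A-A\dg$. By \eqref{gap},
\[
|\lambda_j-\lambda_{j'}|\ge c|j-j'|\lambda_{j'}^{\delta/2}.
\]
As observed in \cite{BG}, for every bounded matrix $B$ the Cauchy--Schwarz inequality gives
\[
\sum_j\Big(\sum_{j'\ne j}\frac{|B_{jj'}||x_{j'}|}{|j-j'|}\Big)^2\le\|B\|^2\sum_j\sum_{j'\ne j}\frac{|x_{j'}|^2}{|j-j'|^2}\le C\|B\|^2\|x\|^2 .
\]
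Applying this to $B=H^{s/2}AH^{(n\delta-s)/2}$, we find that $\cI$ maps $\cA_n$ continuously to $\cA_{n+1}$.

\begin{theorem}\label{thm:osc}
Let $\kappa\ge2$ be an integer. Let $V(\theta,x)$ be real and smooth on $\T^2\times\R$, and bounded together with all its derivatives. Then the conclusions of Theorem \ref{thm:main} hold for
\[
\ii\partial_t\psi=\big(-\partial_x^2+x^{2\kappa}+V(\omega t,x)\big)\psi .
\]
\end{theorem}

\begin{proof}
The operator $H=1-\partial_x^2+x^{2\kappa}$ satisfies \eqref{gap} with $\mu=\frac{\kappa-1}{\kappa+1}$; see \cite{HR} and \cite[Section 5.1]{MR}. The space $\cH^{2n}$ is defined by the conditions $x^a\partial_x^{a'}\psi\in L^2$ for $\frac a{2\kappa}+\frac{a'}2\le n$. Leibniz's rule, interpolation and duality show that $V-1\in C^\infty(\T^2,\cB^0)$.
\end{proof}

\noindent
\emph{Comparison with previous results.} The reducibility theorems of \cite{BG,Ba} allow unbounded perturbations and any number of frequencies, but require small size. For large $V$ the known bounds are those of \cite{MR}.

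\subsection{Smoothing perturbations}

For any $H$ satisfying (H0), conditions (H1)--(H3) hold with $\cA_n=\cB^{-\infty}$ and $\cI=0$. So Theorem \ref{thm:main} applies to smoothing perturbations of any size, with no assumption on the gaps. For example, $H$ may be $1-\Delta$ on an arbitrary closed Riemannian manifold. This also covers smooth Hermitian matrices $V(\theta)$, the setting of \cite{BJL}.

\appendix
\section{Boundary values and scattering theory}\label{s:A}

A Herglotz function is a holomorphic function on $\C_+=\{\im z>0\}$ with nonnegative imaginary part.

\begin{lemma}\label{A1}
{\rm(i)} Let $F:\C_+\to\fS_2$ be holomorphic, with $\im F\ge0$ and $\im F(\ii)\in\fS_1$. Then $F$ has nontangential limits in $\fS_2$ almost everywhere on $\R$.

{\rm(ii)} Let $A$ be self-adjoint, and let $T_1,T_2$ be bounded with $t_n=\|T_n(A-\ii)^{-1}\|_2<\infty$. Then the boundary values $T_1(A-E\mp\ii0)^{-1}T_2^*$ exist in $\fS_2$ almost everywhere. For every bounded interval $I$,
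\[
\big|\{E\in I:\ \|T_1(A-E\mp\ii0)^{-1}T_2^*\|>t\}\big|\le C_I\,t^{-1}\,t_1\,(t_2+\|T_2\|).
\]
The same bound holds with the indices $1$ and $2$ exchanged on the right.
\end{lemma}

\begin{proof}
(i) By the Herglotz representation, $F-\operatorname{Re}F(\ii)$ takes values in $\fS_1$. For Herglotz functions with values in $\fS_1$ the statement is classical \cite{BE,Na}.

(ii) For Hilbert--Schmidt operators $X_1,X_2$, the boundary values of $X_1(A-z)^{-1}X_2^*$ exist in $\fS_2$. Their norm exceeds $t$ on a set of measure at most $C\|X_1\|_2\|X_2\|_2/t$; see \cite{Na,AENSS}. Apply this with $X_n=T_n(A-\ii)^{-1}$ and use
\[
T_1(A-z)^{-1}T_2^*=T_1\frac{A+z}{A^2+1}T_2^*+(1+z^2)X_1(A-z)^{-1}X_2^* .
\]
The last assertion follows by taking adjoints.
\end{proof}

\begin{lemma}\label{A2}
Let $f_n,f$ be scalar Herglotz functions with $f_n\to f$ pointwise on $\C_+$.
\begin{itemize}
\item[(i)] If $f_n(E+\ii0)$ converges almost everywhere, then its limit is $f(E+\ii0)$.
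\item[(ii)] If $f(E+\ii0)$ is real almost everywhere, then $f_n(\cdot+\ii0)\to f(\cdot+\ii0)$ in measure on bounded intervals.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $h_n=1/(f_n+\ii)$ and $h=1/(f+\ii)$ are bounded by $1$, so they are the Poisson integrals of their boundary values. Hence $h_n\to h$ weakly in $L^2(dP)$, where $dP=dE/\pi(1+E^2)$. This proves (i).

We have $|h_n|^2\le-\im h_n$, and in case (ii) we have $|h|^2=-\im h$ on the real axis. Therefore
\[
\limsup\int|h_n|^2dP\le-\im h(\ii)=\int|h|^2dP ,
\]
and the convergence is strong. Since $h\neq0$ almost everywhere, (ii) follows.
\end{proof}

\begin{theorem}[Classical results]\label{A3}\
\begin{itemize}
\item[(i)] {\rm(F. and M. Riesz, Privalov; \cite[Chapter 6]{Po}.)} A conformal map of $\C_+$ onto a Jordan domain with rectifiable boundary extends continuously to the boundary. It preserves null sets of the boundary in both directions, and nontangential approach at almost every point. A holomorphic function on $\C_+$ whose nontangential limit is zero on a set of positive measure vanishes identically.
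\item[(ii)] {\rm(Kato--Birman theory; \cite[Chapter 6]{Ya}.)} Let $A,B$ be self-adjoint and $T$ bounded, with $(A-\ii)^{-1}T-T(B-\ii)^{-1}\in\fS_1$. Then $e^{\ii tA}Te^{-\ii tB}\Pac(B)$ has strong limits as $t\to\pm\infty$. They intertwine $B$ and $A$, and have range in $\Ran\Pac(A)$. If $T=1$, the absolutely continuous parts of $A$ and $B$ are unitarily equivalent.
\item[(iii)] {\rm(Eigenfunction expansion; \cite{PSW}.)} Let $K$ be self-adjoint on $\ell^2$ of a countable set, and let $b$ be a bounded, strictly positive weight with $b(K-\ii)^{-1}\in\fS_2$. Assume that every coordinate vector $g$ lies in the domain of $K$ and satisfies $b^{-1}Kg\in\ell^2$. Then for spectrally almost every $E$ there is $u\ne0$ with $bu\in\ell^2$ and $Ku=Eu$ pointwise.
\end{itemize}
\end{theorem}

\end{document}
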